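\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\e}{\varepsilon}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}

\begin{document}

\title{{\bf Dimension reduction for planar metrics in $\ell_\infty$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the dimension needed to embed $n$-point planar metrics into $\ell_\infty$ with a fixed distortion $D>1$, for every $D\neq 2$. It is $\Theta(\log^2 n)$ when $1<D<2$, and $\Theta(\log n)$ when $D>2$. The upper bounds hold for all graphs that exclude a fixed minor. The case $D=1+\e$ answers a question of Filtser, Gottlieb, and Krauthgamer. To our knowledge, polylogarithmic dimension was previously known to suffice only for $D>3$, and no superlogarithmic lower bound was known for any fixed $D>1$.
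\end{abstract}

\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction}

Assign a positive length to each edge of a finite connected graph $G$, and let $d(u,v)$ be the least total length of a path from $u$ to $v$. A subset $X\subseteq V(G)$ with the distance $d$ is a {\em planar metric} if $G$ is planar, and a {\em $K_h$-minor-free metric} if $G$ has no $K_h$ minor. In particular, planar metrics are $K_5$-minor-free.

Write $\ell_\infty^k$ for $\mathbb R^k$ with the maximum norm. We say that $X$ {\em $D$-embeds} into $\ell_\infty^k$ if there is a map $F:X\to\ell_\infty^k$ with
\begin{equation}\label{eq:embed}
\frac{d(x,y)}{D}\le \|F(x)-F(y)\|_\infty\le d(x,y)\qquad\text{for all } x,y\in X.
\end{equation}
This paper is about the following question. For a fixed $D>1$, what is the least $k=k(n,D)$ such that all $n$-point planar metrics $D$-embed into $\ell_\infty^k$?

\subsection{Dimension reduction in $\ell_\infty$}

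Any $n$-point metric space is isometric to a subset of $\ell_\infty^n$. For general metrics, the dimension must remain polynomial in $n$ at every fixed distortion \cite{Mat96}. Some special families do much better. Linial, London, and Rabinovich \cite{LLR95} embedded trees isometrically into $\ell_\infty^{O(\log n)}$, and Neiman \cite{Nei16} obtained distortion $1+\e$ in dimension $O(\log n)$ for doubling metrics.

For planar metrics, isometric embeddings require dimension $\Omega(n)$, as even cycles show \cite{LLR95}. Rao's method \cite{Rao99} gives constant distortion in dimension $O(\log^2 n)$. Krauthgamer, Lee, Mendel, and Naor \cite{KLMN05} reduced the dimension to $O(\log n)$, for graphs excluding any fixed minor. Filtser \cite{Fil25} then lowered the distortion to $3+\e$, still in dimension $O(\log n)$. See also \cite{CF25} for the dependence on the excluded minor.

Filtser, Gottlieb, and Krauthgamer \cite{FGK20} asked how many coordinates are needed for distortion $1+\e$, for planar graphs or even for graphs of treewidth two. We know of no earlier polylogarithmic bound for planar metrics at any distortion $D\le 3$. We prove two.

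\begin{theorem}\label{thm:main}
For all $h\ge5$ and $\e\in(0,1)$ there is a constant $C=C(h,\e)$ such that every $K_h$-minor-free metric on $n\ge 2$ points
\begin{enumerate}
\item[(a)] $(1+\e)$-embeds into $\ell_\infty^k$ with $k\le C\log^2 n$, and
\item[(b)] $(2+\e)$-embeds into $\ell_\infty^k$ with $k\le C\log n$.
\end{enumerate}
\end{theorem}

Neither the second logarithm in (a) nor the constant $2$ in (b) can be improved.

\begin{theorem}\label{thm:lower}
Let $1\le D<2$, and put $\gamma=2/D-1$. For every $p\ge1$ there is a planar graph of treewidth at most three, with at most $16^p$ vertices, whose metric $D$-embeds into $\ell_\infty^k$ only if
\[
k\ge \frac{2\gamma^2}{\log(1+1/\gamma)}\,p^2 .
\]
\end{theorem}

A volume comparison shows that the star with $n-1$ leaves requires $(1+D)^k\ge n-1$. Together with the two theorems, this gives the order of growth of $k(n,D)$.

\begin{corollary}
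For fixed $D$, we have $k(n,D)=\Theta(\log^2 n)$ if $1<D<2$, and $k(n,D)=\Theta(\log n)$ if $D>2$. The same holds for $K_h$-minor-free metrics, for each fixed $h\ge5$.
\end{corollary}

Three finer questions remain. At $D=2$ exactly, our results place $k(n,D)$ only between $\log n$ and $\log^2 n$. The same gap remains for graphs of treewidth two when $1<D<2$. Finally, our proof gives $C(h,\e)\le\exp(O_h(\e^{-h}))$, and we do not know whether a polynomial in $1/\e$ suffices, as it does for distortion $3+\e$ \cite{Fil25}.

\subsection{Notation}

Logarithms are to base two, and $[m]=\{1,\dots,m\}$. For $A,B\subseteq X$, we let $d(A,B)$ be the least distance between a point of $A$ and a point of $B$, and we put
\[
N(A,\rho)=\{z\in X: d(z,A)\le\rho\}.
\]
The $t$-th coordinate of a map $F$ is $F_t$. From Section \ref{sec:hubs} on, $h\ge5$ is fixed, $X$ is a $K_h$-minor-free metric on $n\ge2$ points, and $\eta$ is the reciprocal of an integer that is at least $100$.

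\subsection{Proof outline and related work}

Our starting point is the theorem of Lee, de Mesmay, and Moharrami \cite{LMM13} that trees $(1+\e)$-embed into $\ell_1^{O_\e(\log n)}$. That theorem has no analogue for planar metrics in $\ell_1$, where polynomial dimension is necessary \cite{BC05}. Its method, however, can be carried over to $\ell_\infty$.

\medskip\noindent
{\bf Scale selection and re-randomization.}
The embedding of \cite{LMM13} is a sum of local pieces. Each piece receives a number of coordinates equal to the logarithm of a ratio of volumes, and these numbers telescope to $O(\log n)$. The pieces are then {\em re-randomized}, that is, composed with random isometries of the target, an idea that \cite{LMM13} takes from Schulman's tree codes \cite{Sch96}. They are examined from the heaviest to the lightest. A heavy piece has few coordinates, so a collision with it is more likely. But there are few heavy pieces, and the union bound converges.

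We follow this scheme in Sections \ref{sec:assignment} and \ref{sec:embedding}. Our pieces are bump functions around well-separated sets, and our isometries are sign changes. The resulting labels play the role of the prefix-free codes in \cite{KLMN05,Fil25}, which are the closest earlier constructions. Choosing the labels in the manner of \cite{LMM13} lets us work with sets that are not nested across scales.

\medskip\noindent
{\bf Covering pairs.}
Two bumps of opposite signs, around sets at distance $\sigma$, separate those sets by $\sigma$. We therefore need a bounded number of families of $\sigma$-separated sets, such that any two points at distance $r$ lie in different sets of one family. We show in Section \ref{sec:pairs} that $\sigma$ can be taken arbitrarily close to $r/2$. This is the step that improves $3+\e$ to $2+\e$.

The proof gives each point a bounded set of {\em hubs}, through which its distances at scale $r$ are almost realized. We obtain these from the shortcut partitions of \cite{CCLMST24} and the weak coloring numbers of \cite{HOQRS17}. Bourneuf and Pilipczuk \cite{BP25} developed such a metric version of weak coloring numbers, and we claim no novelty for its existence.

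\medskip\noindent
{\bf Distortion close to one.}
In Section \ref{sec:thresholds} we give each hub an independent random threshold, and keep the points that are farther from each of their hubs than its threshold. With constant probability, the distance to this random set preserves a given distance up to a factor $1+\e$. Random labels on weakly reachable vertices were used earlier for sketching distances in unweighted graphs \cite{EHK22}. This step costs $O(\log n)$ coordinates per scale. Widely separated scales can then share coordinates, as in \cite[Section 3.2]{LMM13}, so we pay for only $O(\log n)$ scales.

\medskip\noindent
{\bf Why the threshold is two.}
Scale selection works because a light piece spends its many coordinates only on itself. Below distortion two, we can force a light part of a graph to spend $\Omega(\log n)$ coordinates on a heavy part. Doing this at every level of the diamond graph, and using the quadrilateral inequality as in \cite{NR03}, yields Theorem \ref{thm:lower}. We begin with this example.

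\section{Warm-up: Diamonds with many diagonals}\label{sec:warmup}

Fix an integer $m\ge2$. A {\em diamond of size $L$} between $u$ and $v$ consists of:
\begin{itemize}
\item a cycle $u,a,v,b$ whose four edges have length $L/2$ and are called {\em heavy};
\item for each $i\in[m]$, a path $a,x_i,y_i,b$ whose edges have lengths $L/2$, $L$, $L/2$, in this order.
\end{itemize}
Let $G_0$ be a single heavy edge of length $1$. To obtain $G_{j+1}$, replace every heavy edge $uv$ of $G_j$ by a diamond between $u$ and $v$ whose size is the length of that edge.

The $m$ paths of a diamond can be drawn inside its cycle, so $G_p$ is planar. The bags $\{u,v,a,b\}$ and $\{a,b,x_i,y_i\}$ form a tree decomposition of width three. The number of vertices is $2+(2m+2)(4^p-1)/3$, which is at most $16^p$ when $m=4^p$ and $p\ge 1$.

\subsection{A single diamond}

Inside a diamond of size $L$, the distance from $u$ to $v$ is $L$. Hence a replacement does not change the distances between existing vertices.

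\begin{observation}\label{obs:dist}
In every diamond of size $L$ used to build $G_p$, we have $d(x_i,y_j)\ge 2L$ for $i\ne j$.
\end{observation}

\begin{proof}
We may compute in the graph in which this diamond first appears. There $a$ and $b$ are not adjacent, and all their edges have length $L/2$, so $d(a,b)\ge L$. A path from $x_i$ to $y_j$ begins by going to $a$ at cost $L/2$, or to $b$ at cost $3L/2$. It ends by coming from $b$ at cost $L/2$, or from $a$ at cost $3L/2$. If both cheaper options are used, the path must also join $a$ to $b$. In every case its length is at least $2L$.
\end{proof}

\begin{lemma}\label{lem:diamond}
Let $F:V(G_p)\to\ell_\infty^k$ satisfy \eqref{eq:embed} with $D<2$, and let $\gamma=2/D-1$. In every diamond of size $L$,
\[
\|F(a)-F(b)\|_2^2\ge \frac{\gamma^2\log m}{\log(1+1/\gamma)}\,L^2 .
\]
\end{lemma}

\begin{proof}
Let $I=\{t\in[k]:|F_t(a)-F_t(b)|\ge\gamma L\}$. Take $i\ne j$. By Observation \ref{obs:dist}, some coordinate $t$ has
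\[
|F_t(x_i)-F_t(y_j)|\ge 2L/D=(1+\gamma)L .
\]
Since $d(x_i,a)+d(b,y_j)\le L$, this coordinate belongs to $I$. Since $d(x_j,y_j)\le L$, it also satisfies $|F_t(x_i)-F_t(x_j)|\ge\gamma L$.

Thus the projections of $F(x_1),\dots,F(x_m)$ to $\mathbb R^I$ are $\gamma L$-separated in the maximum norm. They lie in a cube of side $L$ centered at the projection of $F(a)$. The open cubes of side $\gamma L$ around them are disjoint, and are contained in a cube of side $(1+\gamma)L$. It follows that $m\le(1+1/\gamma)^{|I|}$. Each coordinate in $I$ contributes at least $\gamma^2L^2$ to $\|F(a)-F(b)\|_2^2$.
\end{proof}

\subsection{The recursion}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Take $m=4^p$, and let $F:V(G_p)\to \ell_\infty^k$ satisfy \eqref{eq:embed}. For a heavy edge $uv$ of length $L$ in any of $G_0,\dots,G_p$, define
\[
\Phi(uv)=\frac{\|F(u)-F(v)\|_2^2}{L^2}.
\]
Every coordinate of $F$ is $1$-Lipschitz, so $0\le\Phi(uv)\le k$.

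For four points of a Euclidean space, the sum of the squared sides of the quadrilateral is at least the sum of its squared diagonals. Apply this to $F(u),F(a),F(v),F(b)$ in the diamond that replaces $uv$. Its heavy edges have length $L/2$, so
\[
\frac{\Phi(ua)+\Phi(av)+\Phi(vb)+\Phi(bu)}4\ \ge\ \Phi(uv)+\frac{\|F(a)-F(b)\|_2^2}{L^2}\ \ge\ \Phi(uv)+\frac{2p\gamma^2}{\log(1+1/\gamma)},
\]
by Lemma \ref{lem:diamond}. Start from the edge of $G_0$, and pass $p$ times to the new heavy edge with the largest value of $\Phi$. The last edge has $\Phi\ge 2p^2\gamma^2/\log(1+1/\gamma)$, and this is a lower bound on $k$.
\end{proof}

\section{Hubs and scales}\label{sec:hubs}

We first reduce Theorem \ref{thm:main} to a statement about a polynomial range of distances. Then we construct the hubs, which is the only place where the excluded minor is used.

\subsection{Multi-scale embeddings}

Let $R>0$, $M\ge2$, and $\alpha\in(0,1]$. An {\em $\alpha$-map for the range $[R,MR]$} is a $1$-Lipschitz map $F:X\to\ell_\infty^k$ such that $\|F(x)\|_\infty\le 2MR$ for all $x$, and
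\[
\|F(x)-F(y)\|_\infty\ge\alpha\,d(x,y)\qquad\text{whenever } R\le d(x,y)\le MR.
\]
The two parts of the next theorem are proved in Sections \ref{sec:thresholds} and \ref{sec:embedding}.

\begin{theorem}\label{thm:range}
There is a constant $C'=C'(h,\eta)\le\exp(O_h(\eta^{-h}))$ such that, for all $R>0$ and $M\ge n$, the range $[R,MR]$ has
\begin{enumerate}
\item[(a)] a $(1-2\eta)$-map of dimension at most $C'\log n\log M$, and
\item[(b)] a $(\frac12-6\eta)$-map of dimension at most $C'\log M$.
\end{enumerate}
\end{theorem}

Distant ranges can be placed in the same coordinates. The proof uses the standard device of contracting very short distances; compare \cite{Fil25}.

\begin{lemma}\label{lem:glue}
Let $M=\lceil 5n/\eta\rceil$. Suppose that each range $[M^i,M^{i+1}]$, $i\in\mathbb Z$, has an $\alpha$-map of dimension at most $k$. Then there is $F:X\to\ell_\infty^{3k}$ such that, for all $x,y\in X$,
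\[
(\alpha-2\eta)\,d(x,y)\le\|F(x)-F(y)\|_\infty\le(1+\eta)\,d(x,y).
\]
\end{lemma}

\begin{proof}
We use only the finitely many indices $i$ whose range contains a distance of $X$. Fix such an $i$, and let $\theta=M^{i-1}$. In the complete graph on $X$, give the edge $xy$ length $0$ if $d(x,y)\le\theta$, and length $d(x,y)$ otherwise. Let $d_\theta$ be the resulting shortest-path pseudometric. A simple path has fewer than $n$ edges, so $d-n\theta\le d_\theta\le d$.

Replace each coordinate $f$ of the $i$-th $\alpha$-map by
\[
\tilde f(x)=\min_{z\in X}\big(f(z)+d_\theta(x,z)\big).
\]
This function is $1$-Lipschitz for $d_\theta$, and satisfies $\max(f-n\theta,\min f)\le\tilde f\le f$. After padding with zeros, we obtain a $1$-Lipschitz map $H^i:X\to\ell_\infty^k$ with three properties:
\begin{enumerate}
\item[(i)] $\|H^i(x)\|_\infty\le2M^{i+1}$ for all $x$;
\item[(ii)] $H^i(x)=H^i(y)$ if $d(x,y)\le M^{i-1}$;
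\item[(iii)] $\|H^i(x)-H^i(y)\|_\infty\ge(\alpha-\eta)\,d(x,y)$ if $M^i\le d(x,y)\le M^{i+1}$.
\end{enumerate}
For (iii) we used $n\theta\le\eta M^i$. Add up the maps $H^i$ within each residue class of $i$ modulo $3$, and let $F$ be the concatenation of the three sums.

Fix $x\ne y$, and write $\delta=d(x,y)$. If $\delta>M^{i-1}$, then by (i) the indices $i-3,i-6,\dots$ together contribute at most
\begin{equation}\label{eq:tail}
\sum_{j\ge1}4M^{i-3j+1}\le5M^{i-2}\le\eta\delta
\end{equation}
to $\|F(x)-F(y)\|_\infty$.

For the upper bound, take in each residue class the largest index $i$ in use with $\delta>M^{i-1}$. Larger indices contribute nothing by (ii), and if there is no such $i$ the whole class contributes nothing. The index $i$ contributes at most $\delta$, and \eqref{eq:tail} bounds the rest.

For the lower bound, take $i$ with $M^i\le\delta\le M^{i+1}$. The indices $i+3,i+6,\dots$ contribute nothing by (ii). Now combine (iii) with \eqref{eq:tail}.
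\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\eta=1/\lceil100/\e\rceil$ and $M=\lceil5n/\eta\rceil$, so that $\log M=O(\log(1/\eta)\log n)$. Apply Lemma \ref{lem:glue} to the maps of Theorem \ref{thm:range}, and divide by $1+\eta$. The two distortions are at most
\[
\frac{1+\eta}{1-4\eta}\le1+\e\qquad\text{and}\qquad\frac{1+\eta}{\frac12-8\eta}\le2+\e .\qedhere
\]
\end{proof}

\subsection{Hub systems}

We rely on two published results. The first is a weak form of the shortcut partition theorem of Chang, Conroy, Le, Milenkovi\'c, Solomon, and Than.

\begin{theorem}[\cite{CCLMST24}]\label{thm:shortcut}
For every $h$ there is an integer $\kappa=\kappa(h)\ge 1$ with the following property. Let $G$ be a connected $K_h$-minor-free graph with positive edge lengths, and let $\Delta>0$. Then $V(G)$ can be partitioned into {\em cells}, each inducing a connected subgraph of diameter at most $\Delta$, so that the following holds. If $d(u,v)\le\Delta$, then the cells of $u$ and $v$ are joined by a path with at most $\kappa$ edges in the graph obtained by contracting all cells.
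\end{theorem}

Suppose that the vertices of an unweighted graph are linearly ordered. A vertex $q$ is {\em weakly $\ell$-reachable} from $p$ if there is a walk from $p$ to $q$, with at most $\ell$ edges, on which $q$ is the smallest vertex. We allow $q=p$.

\begin{theorem}[\cite{HOQRS17}]\label{thm:wcol}
For $h\ge4$ and $\ell\ge1$, every $K_h$-minor-free graph has a vertex ordering in which at most $O_h(\ell^{h-1})$ vertices are weakly $\ell$-reachable from any given vertex.
\end{theorem}

The next lemma collects what we need. Its coloring is the usual greedy coloring associated with weak reachability \cite{Zhu09}.

\begin{lemma}\label{lem:hubs}
There is an integer $w=O_h(\eta^{-(h-1)})$ such that the following holds for every $r>0$. In some metric space containing $X$, there are a finite linearly ordered set $\cQ$ of {\em hubs}, a coloring $\chi:\cQ\to[w]$, and sets $W(x)\subseteq\cQ$ for $x\in X$, with these properties.
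\begin{enumerate}
\item[(H1)] The coloring $\chi$ is injective on $W(x)$, and $d(x,q)\le3r$ for all $q\in W(x)$.
\item[(H2)] If $d(x,y)\le2r$, then some $q\in W(x)\cap W(y)$ has $d(x,q)+d(q,y)\le d(x,y)+\eta r$.
\item[(H3)] Let $0\le s\le3$, let $x_0,\dots,x_s\in X$, and let $q\in W(x_0)$. Suppose that for each $i\in[s]$ the set $W(x_{i-1})\cap W(x_i)$ contains a hub $q_i\ge q$. If $W(x_s)$ contains a hub of color $\chi(q)$, then that hub is $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G$ be the graph that defines $X$, and put $\Delta=\eta r/(8\kappa)$. Subdivide the edges of $G$ until all have length at most $\Delta$. This preserves distances and creates no $K_h$ minor. Apply Theorem \ref{thm:shortcut}, and let $H$ be the graph obtained by contracting the cells. It is a minor of the subdivided graph, so it is $K_h$-minor-free.

Choose one vertex in every cell, let $\cQ$ be the set of chosen vertices, and identify $\cQ$ with $V(H)$. Write $\bar z$ for the chosen vertex in the cell of $z$. Then $d(z,\bar z)\le\Delta$, and hubs adjacent in $H$ are at distance at most $3\Delta$.

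Put $\ell=\kappa(\lceil4r/\Delta\rceil+1)=O_h(1/\eta)$. By Theorem \ref{thm:wcol}, we can order $\cQ$ so that at most $w=O_h(\eta^{-(h-1)})$ hubs are weakly $8\ell$-reachable from any hub. Color the hubs in increasing order. Give each one a color in $[w]$ not used by any other hub that is weakly $8\ell$-reachable from it. Let $W(x)$ consist of the hubs that are weakly $\ell$-reachable from $\bar x$ and lie within distance $3r$ of $x$.

To prove (H2), follow a shortest path from $x$ to $y$, always jumping to the last vertex within distance $\Delta$ of the current one. Any two consecutive jumps cover more than $\Delta$. So we get vertices $x=z_0,\dots,z_p=y$ on the path, with $d(z_{i-1},z_i)\le\Delta$ and $p\le4r/\Delta+1$. Join each $\bar z_{i-1}$ to $\bar z_i$ by at most $\kappa$ edges of $H$. This gives a walk from $\bar x$ to $\bar y$ with at most $\ell$ edges. Its smallest vertex $q$ is weakly $\ell$-reachable from both ends, and lies within $\Delta+3\kappa\Delta\le4\kappa\Delta$ of some $z_i$. Therefore
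\[
d(x,q)+d(q,y)\le d(x,y)+8\kappa\Delta=d(x,y)+\eta r\le3r,
\]
and $q\in W(x)\cap W(y)$.

To prove (H3), let $q'\in W(x_s)$ have color $\chi(q)$. Concatenate the walks that witness the assumed memberships, in the order
\[
q,\ \bar x_0,\ q_1,\ \bar x_1,\ \dots,\ q_s,\ \bar x_s,\ q'.
\]
The result has at most $(2s+2)\ell\le8\ell$ edges. Up to $\bar x_s$ all its vertices are at least $q$, and from there on they are at least $q'$. So the smaller of $q,q'$ is weakly $8\ell$-reachable from the larger. Their colors agree, and hence $q=q'$.

The case $s=0$ of (H3) shows that $\chi$ is injective on $W(x)$. The rest of (H1) holds by definition.
\end{proof}

\section{A single scale}

In this section we fix $r>0$, together with the hubs given by Lemma \ref{lem:hubs}. By (H1), each set $W(x)$ has at most $w$ elements.

\subsection{Random thresholds}\label{sec:thresholds}

\begin{lemma}\label{lem:threshold}
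There is a random $1$-Lipschitz function $f:X\to[0,2r]$ such that, whenever $r\le d(x,y)\le2r$,
\[
\mathbb P\big[f(y)-f(x)\ge(1-2\eta)\,d(x,y)\big]\ \ge\ \beta:=(3/\eta+1)^{-2w}.
\]
\end{lemma}

\begin{proof}
For each $q\in\cQ$, choose $u_q$ independently and uniformly from $\{0,\eta r,2\eta r,\dots,3r\}$. Define
\[
S=\{z\in X: d(z,q)\ge u_q\text{ for all }q\in W(z)\},\qquad f(z)=\min\{d(z,S),2r\},
\]
with $f=2r$ if $S$ is empty.

Fix $x$ and $y$, and consider the event that
\[
u_q=\eta r\left\lfloor\frac{d(x,q)}{\eta r}\right\rfloor\ \text{ for all } q\in W(x),\qquad u_q=3r\ \text{ for all } q\in W(y)\setminus W(x).
\]
These are admissible values by (H1). The event prescribes at most $2w$ thresholds, so it has probability at least $\beta$. Assume that it occurs. Then $x\in S$, and $f(x)=0$.

Let $z\in S$ have $d(z,y)\le2r$, and take the hub $q\in W(z)\cap W(y)$ provided by (H2). We have $u_q\le d(z,q)\le2r+\eta r<3r$, which forces $q\in W(x)$. Hence $d(z,q)\ge u_q\ge d(x,q)-\eta r$, and
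\[
d(z,y)\ge d(z,q)+d(q,y)-\eta r\ge d(x,q)+d(q,y)-2\eta r\ge d(x,y)-2\eta r.
\]
Since $r\le d(x,y)\le2r$, it follows that $f(y)\ge(1-2\eta)\,d(x,y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:range}(a)]
For each scale $r=2^iR$ with $0\le i\le\log M$, take $\lceil2\beta^{-1}\ln n\rceil$ independent samples from Lemma \ref{lem:threshold}, and use all of them as coordinates. The resulting map is $1$-Lipschitz and bounded by $2MR$. A pair with distance in $[R,MR]$ has distance in $[r,2r]$ for one of these scales. The probability that all samples at that scale fail for the pair is at most $n^{-2}$. There are fewer than $n^2$ pairs, so some outcome is a $(1-2\eta)$-map. Its dimension is $O(\beta^{-1}\log n\log M)$.
\end{proof}

\subsection{Covering pairs}\label{sec:pairs}

Put $\sigma=(\frac12-3\eta)r$. An {\em $r$-family} is a collection of non-empty subsets of $X$, each of diameter at most $3r$, any two of which are at distance greater than $\sigma$. The aim of this subsection is the following statement.

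\begin{theorem}\label{thm:pairs}
There are at most $m=2(3/\eta+2)^{2w}$ $r$-families such that any $x,y\in X$ with $d(x,y)\ge r$ lie in two different sets of one of these families.
\end{theorem}

Call distinct points $u,v\in X$ {\em linked} if $d(u,v)\le\sigma$. In the rest of this subsection, ``connected'' and ``component'' refer to the graph of links. For each link $uv$, fix a hub $q\in W(u)\cap W(v)$ as in (H2), and call it the {\em hub of the link}.

The {\em type} of a point $x$ is the partial function on $[w]$ that sends $\chi(q)$ to $\lfloor d(x,q)/(\eta r)\rfloor$, for each $q\in W(x)$. It is well defined by (H1), and there are at most $(3/\eta+2)^w$ types. A {\em class} is the set of all points of a given type.

\begin{observation}\label{obs:type}
Let $q$ be the hub of a link $uv$. If $u'$ has the type of $u$, $v'$ has the type of $v$, and $q\in W(u')\cap W(v')$, then $d(u',v')\le r/2$.
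\end{observation}

Indeed, $d(u',q)+d(q,v')\le d(u,q)+d(q,v)+2\eta r\le\sigma+3\eta r=r/2$. The next lemma shows that the smallest hub spreads through a connected set.

\begin{lemma}\label{lem:spread}
Let $Z\subseteq X$ be connected, with $|Z|\ge2$. Among the links inside $Z$, let $uv$ be one with the smallest hub $q$. If every point of $Z$ has the type of $u$ or the type of $v$, then $q\in W(z)$ for all $z\in Z$. In particular, a connected subset of a single class has diameter at most $r/2$.
\end{lemma}

\begin{proof}
By the assumption on types, every point of $Z$ has a hub of color $\chi(q)$. Suppose that $q\in W(z)$, and that $zz'$ is a link inside $Z$. The hub of this link is at least $q$, so (H3) with $s=1$ gives $q\in W(z')$. As $q\in W(u)$ and $Z$ is connected, the first claim follows. The second follows from Observation \ref{obs:type}.
\end{proof}

\begin{lemma}\label{lem:two}
Let $A$ and $B$ be classes, and let $Z\subseteq A\cup B$ be connected. Then $\diam(Z)\le3r$, and at least one of the following holds:
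\begin{enumerate}
\item[(i)] $d(x,y)\le r/2$ for all $x\in Z\cap A$ and $y\in Z\cap B$;
\item[(ii)] $\diam(Z\cap A)\le r/2$;
\item[(iii)] $\diam(Z\cap B)\le r/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $Z$ lies in one class, Lemma \ref{lem:spread} applies. So assume that $A\ne B$ and that $Z$ meets both. Let $uv$ be a link inside $Z$ with the smallest hub $q$.

\medskip\noindent
{\bf Case I: $u$ and $v$ lie in different classes.}
Lemma \ref{lem:spread} and Observation \ref{obs:type} give (i). Since $Z$ meets both classes, (i) implies $\diam(Z)\le r$.

\medskip\noindent
{\bf Case II: $u$ and $v$ lie in the same class.}
By symmetry, assume that $u,v\in A$. We claim that $q\in W(z)$ for all $z\in Z\cap A$. Take a simple path of links from $u$ to $z$ inside $Z$, and let $x,x'$ be consecutive points of $A$ on it. It suffices to show that $q\in W(x)$ implies $q\in W(x')$. Note that $x'$ has a hub of color $\chi(q)$, because it has the type of $u$.

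Let $y_1,\dots,y_j\in B$ be the points of the path between $x$ and $x'$. If $j=0$, apply (H3) to the sequence $x,x'$. If $j=1$, apply it to $x,y_1,x'$. In both cases the required hubs are hubs of links inside $Z$, so they are at least $q$.

If $j\ge2$, apply Lemma \ref{lem:spread} to the connected subset $\{y_1,\dots,y_j\}$ of $B$. It shows that $W(y_1)\cap W(y_j)$ contains the hub of a link inside $Z$, which is again at least $q$. Now apply (H3) to $x,y_1,y_j,x'$. This proves the claim, and (ii) follows from Observation \ref{obs:type}.

Finally, each component of $Z\cap B$ has diameter at most $r/2$ by Lemma \ref{lem:spread}, and is linked to a point of $Z\cap A$. So every point of $Z$ is within distance $r$ of $Z\cap A$, and $\diam(Z)\le5r/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pairs}]
For each ordered pair $(A,B)$ of classes, we take two families:
\[
\cC(A,B)=\text{the components of }A\cup B,\qquad
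\cC'(A,B)=\text{the components of }A\cup\{y\in B:d(y,A)>\sigma\}.
\]
Distinct components are at distance greater than $\sigma$. Each has diameter at most $3r$ by Lemma \ref{lem:two}. So these are $r$-families, and there are at most $m$ of them.

Let $d(x,y)\ge r$, and let $A$ and $B$ be the classes of $x$ and $y$. If $d(y,A)>\sigma$, then $x$ and $y$ lie in different sets of $\cC'(A,B)$, because no link joins the two parts of the union defining that family. If $d(x,B)>\sigma$, we use $\cC'(B,A)$ in the same way.

Otherwise there are $x'\in A$ and $y'\in B$ with $d(x',y)\le\sigma$ and $d(x,y')\le\sigma$. Suppose that $x$ and $y$ lie in the same set $Z$ of $\cC(A,B)$. Then $x',y'\in Z$ as well. Alternative (i) of Lemma \ref{lem:two} gives $d(x,y)\le r/2$. Alternative (ii) gives
\[
d(x,y)\le d(x,x')+d(x',y)\le r/2+\sigma<r,
\]
and (iii) gives the same bound through $y'$. Each is a contradiction. So $x$ and $y$ lie in different sets of $\cC(A,B)$.
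\end{proof}

\section{Scale assignment}\label{sec:assignment}

Fix scales $r_1<\dots<r_J$ with $r_{j+1}\ge15r_j/\eta$, and an $r_j$-family $\cC_j$ for each $j\in[J]$. Members of different families are treated as different objects, even if they are equal as sets. Put
\[
\sigma_j=\Big(\frac12-3\eta\Big)r_j,\qquad s_j=\frac{\sigma_j}2-\eta r_j .
\]
The set $C\in\cC_j$ will carry a bump of height $s_j$. In this section we decide which coordinates that bump may use.

\subsection{Scale selectors}

For $C\in\cC_j$, define an inner and an outer volume,
\[
a(C)=|N(C,\sigma_j/2)|,\qquad b(C)=|N(C,11r_j)|,
\]
and assign to $C$ the interval of integers
\[
I(C)=\big\{\,j+\lfloor\log a(C)\rfloor,\ \dots,\ j+\lfloor\log b(C)\rfloor\,\big\}.
\]
Every such interval is contained in $[k]$, where $k=J+\lfloor\log n\rfloor$. The length of $I(C)$ is roughly $1+\log(b(C)/a(C))$, and corresponds to the branching factor of \cite[Section 4.1]{LMM13}.

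\subsection{Properties of the scale selectors}

The first lemma says that bumps which overlap never share a coordinate.

\begin{lemma}\label{lem:apart}
If $C\in\cC_j$ and $C'\in\cC_{j'}$ are distinct and $I(C)\cap I(C')\ne\emptyset$, then $d(C,C')\ge s_j+s_{j'}$.
\end{lemma}

\begin{proof}
If $j=j'$, then $d(C,C')>\sigma_j\ge2s_j$. Let $j<j'$, and suppose that $d(C,C')<s_j+s_{j'}$. As $\diam(C)\le3r_j$, every $z\in N(C,11r_j)$ satisfies
\[
d(z,C')\le11r_j+3r_j+s_j+s_{j'}\le15r_j+s_{j'}\le\eta r_{j'}+s_{j'}=\sigma_{j'}/2 .
\]
Hence $b(C)\le a(C')$. Together with $j<j'$, this gives $\max I(C)<\min I(C')$, a contradiction.
\end{proof}

Call distinct sets $C,C'\in\cC_j$ {\em neighbors} if $d(C,C')\le2r_j$. The second lemma says that a set shares many coordinates with its heavier neighbors.

\begin{lemma}\label{lem:sum}
Let $C\in\cC_j$, and let $\mathcal H$ be the set of neighbors $C'$ of $C$ with $a(C')\ge a(C)$. Then
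\[
\sum_{C'\in\mathcal H}2^{-|I(C)\cap I(C')|}<1 .
\]
\end{lemma}

\begin{proof}
Put $v=|N(C,6r_j)|$. Members of $\cC_j$ have diameter at most $3r_j$, so every neighbor $C'$ of $C$ satisfies
\[
N(C',\sigma_j/2)\subseteq N(C,6r_j)\subseteq N(C',11r_j).
\]
Thus $a(C')\le v\le\min\{b(C),b(C')\}$. For $C'\in\mathcal H$, both $I(C)$ and $I(C')$ therefore contain all integers from $j+\lfloor\log a(C')\rfloor$ to $j+\lfloor\log v\rfloor$. There are more than $\log(v/a(C'))$ of these, so
\[
2^{-|I(C)\cap I(C')|}\le a(C')/v .
\]
The sets $N(C',\sigma_j/2)$, for $C'\in\mathcal H\cup\{C\}$, are pairwise disjoint subsets of $N(C,6r_j)$. Hence $\sum_{C'\in\mathcal H}a(C')\le v-a(C)<v$.
\end{proof}

\section{The embedding}\label{sec:embedding}

We keep the notation of Section \ref{sec:assignment}, and complete the proof of Theorem \ref{thm:range}.

\subsection{The construction}

For $C\in\cC_j$, define the bump
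\[
g_C(z)=\max\{0,\ s_j-d(z,C)\}.
\]
A {\em label} for $C$ is a vector $\lambda(C)\in\{-1,0,1\}^k$ whose support is exactly $I(C)$. Given labels for all sets, we put
\begin{equation}\label{eq:F}
F(z)=\sum_{j=1}^J\ \sum_{C\in\cC_j}g_C(z)\,\lambda(C).
\end{equation}

\medskip\noindent
{\bf Re-randomization.}
Changing the signs in one label composes one term of \eqref{eq:F} with an isometry of $\ell_\infty^k$. We use this freedom once for each set.

\begin{lemma}\label{lem:labels}
The labels can be chosen so that, for any two neighbors $C$ and $C'$, there is $t\in I(C)\cap I(C')$ with $\lambda_t(C)=-\lambda_t(C')$.
\end{lemma}

\begin{proof}
Treat each family $\cC_j$ separately, and go through its sets in non-increasing order of $a(C)$. On reaching $C$, choose the signs of $\lambda(C)$ independently and uniformly. For a neighbor $C'$ that is already labeled, the probability that the two labels agree on all of $I(C)\cap I(C')$ is $2^{-|I(C)\cap I(C')|}$. By Lemma \ref{lem:sum}, these probabilities sum to less than one. Fix an outcome in which none of these agreements occurs, and move to the next set.
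\end{proof}

\subsection{The analysis}

\begin{lemma}\label{lem:analysis}
With the labels of Lemma \ref{lem:labels}, the map $F:X\to\ell_\infty^k$ is $1$-Lipschitz, and $\|F(z)\|_\infty\le r_J$ for all $z$. If $x$ and $y$ lie in different sets of $\cC_j$ and $d(x,y)\le2r_j$, then
\[
\|F(x)-F(y)\|_\infty\ge\Big(\frac12-5\eta\Big)r_j .
\]
\end{lemma}

\begin{proof}
Fix a coordinate $t$. Say that $C$ is {\em active at $z$} if $t\in I(C)$ and $g_C(z)>0$. Suppose that $C\in\cC_j$ is active at $u$, and that a different $C'\in\cC_{j'}$ is active at $v$. By Lemma \ref{lem:apart},
\begin{equation}\label{eq:active}
g_C(u)+g_{C'}(v)=s_j+s_{j'}-d(u,C)-d(v,C')\le d(C,C')-d(u,C)-d(v,C')\le d(u,v).
\end{equation}
Taking $u=v$ shows that at most one set is active at each point. So $F_t(z)=\lambda_t(C)g_C(z)$ if $C$ is active at $z$, and $F_t(z)=0$ if no set is. In particular, $|F_t(z)|\le r_J$.

If different sets are active at $u$ and at $v$, then \eqref{eq:active} gives $|F_t(u)-F_t(v)|\le d(u,v)$. Otherwise $|F_t(u)-F_t(v)|$ is zero or equals $|g_C(u)-g_C(v)|$ for a single set $C$, and $g_C$ is $1$-Lipschitz. This proves the Lipschitz bound.

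Finally, let $x\in C$ and $y\in C'$, where $C,C'\in\cC_j$ are distinct and $d(x,y)\le2r_j$. These sets are neighbors. Take the coordinate $t$ given by Lemma \ref{lem:labels}. In that coordinate $C$ is active at $x$ and $C'$ is active at $y$. Both bumps equal $s_j$ at these points, and their signs are opposite. Therefore $|F_t(x)-F_t(y)|=2s_j=(\frac12-5\eta)r_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:range}(b)]
Consider the scales $\rho_i=(1+\eta)^iR$ for $0\le i\le\log_{1+\eta}M$. Theorem \ref{thm:pairs} gives $\rho_i$-families $\cC^{i,1},\dots,\cC^{i,m}$, where we add empty families if there are fewer than $m$.

Let $L=\lceil\log_{1+\eta}(15/\eta)\rceil$. Scales whose indices are congruent modulo $L$ differ by a factor of at least $15/\eta$. For each residue class modulo $L$ and each $c\in[m]$, apply Lemma \ref{lem:analysis} to the families $\cC^{i,c}$ with $i$ in that class. Let $F$ be the concatenation of these maps, of which there are at most $mL$. It is $1$-Lipschitz and bounded by $MR$. Since $M\ge n$, its dimension is at most
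\[
mL\,\big(1+\log_{1+\eta}M+\log n\big)\le\exp(O_h(\eta^{-h}))\log M .
\]

Suppose that $R\le d(x,y)\le MR$, and choose $i$ with $\rho_i\le d(x,y)<(1+\eta)\rho_i$. By Theorem \ref{thm:pairs}, the points $x$ and $y$ lie in different sets of $\cC^{i,c}$ for some $c$. Lemma \ref{lem:analysis} then yields
\[
\|F(x)-F(y)\|_\infty\ge\Big(\frac12-5\eta\Big)\rho_i\ge\Big(\frac12-6\eta\Big)d(x,y).
\]
Thus $F$ is a $(\frac12-6\eta)$-map for the range $[R,MR]$.
\end{proof}

\end{document}
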